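\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
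\DeclareMathOperator{\dist}{dist}

\title{Collision-free periodic solutions\\ for the perturbed $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $N$-body problem in $\R^d$, $d\ge2$, with arbitrary masses and a potential homogeneous of degree $-\alpha$, $0<\alpha<2$, under a smooth, $T$-periodic, translation invariant perturbation. If $(N,\alpha)\neq(2,1)$, we prove that there are always infinitely many $T$-periodic solutions without collisions. No smallness, symmetry or genericity is assumed. In the remaining case, the perturbed Kepler problem, we show that there may be none.

In particular, the Newtonian problem of $N\ge3$ bodies with smooth $T$-periodic forcing terms has infinitely many collision-free $T$-periodic solutions if and only if the total forcing has zero mean.
\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification}. 70F10, 34C25, 37J46, 70F16.}

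\section{Introduction}

We study the perturbed $N$-body problem
\begin{equation}\label{eq:main}
m_i\ddot q_i=-\sum_{j\ne i}m_im_j\frac{q_i-q_j}{|q_i-q_j|^{\alpha+2}}+\nabla_{q_i}W(t,q),
\qquad q_i\in\R^d,\quad i=0,\dots,n,
\end{equation}
where $N=n+1\ge2$, $d\ge2$, $0<\alpha<2$ and the masses $m_i>0$ are arbitrary. The Newtonian case is $\alpha=1$. We fix a period $T>0$ and use the following terminology.

\begin{definition}
A perturbation $W$ is \emph{admissible} if it is of class $C^\infty$ on $\R\times\R^{dN}$, $T$-periodic in $t$, and unchanged when all the bodies are translated by the same vector. A solution of \eqref{eq:main} is \emph{classical} if $q_i(t)\neq q_j(t)$ for all $t$ and all $i\ne j$. Solutions that differ by a constant translation are identified.
\end{definition}

When $N=2$ and $\alpha=1$, system \eqref{eq:main} reduces to the perturbed Kepler problem
\begin{equation}\label{eq:kepler}
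\ddot x=-\frac{x}{|x|^3}+\nabla_xW(t,x).
\end{equation}
For general $W$, the $T$-periodic solutions of \eqref{eq:kepler} have been found in a generalized sense, which allows collisions across which energy and direction are continuous. Such solutions were obtained in \cite{BOZ} for small $W$ and $d=2,3$, and in \cite{BDP} for subquadratic $W$ and $d=2$. Barutello, Ortega and Verzini \cite{BOV} found infinitely many of them for $W=\scalar{p(t)}{x}$ and $d=2,3$. Zhao \cite{Zhao} extended this to every smooth $W$ and every $d$. None of these arguments rules out collisions. The role of generalized solutions for non-Newtonian potentials is raised as a question in \cite{BOV}, and the extension to $N$ bodies is left open in \cite{Zhao}. For $N=2$ and $\alpha\ne1$, classical solutions are known when $W$ is small \cite{ACZ89,BDF}, and also when $\alpha>1$ and $d\ge3$ under global conditions on the potential \cite{Tanaka}.

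For $N\ge3$ the time-periodic problem has been studied by variational methods; see \cite{ACZ}. Bahri and Rabinowitz \cite{BR}, for three bodies, and Majer and Terracini \cite{MT} obtained infinitely many periodic solutions under the strong force condition. For a homogeneous singularity this condition means $\alpha\ge2$, so it excludes gravitation. For $\alpha<2$ these methods give solutions that may collide \cite{BR,Riahi}. Collisions have been excluded for minimizers in classes of symmetric loops \cite{ST,Chenciner,FT}, but a general perturbation destroys the symmetry. To our knowledge, it was not known whether the Newtonian three-body problem with an arbitrary admissible perturbation has even one classical $T$-periodic solution.

We determine exactly when classical solutions always exist.
\begin{quote}\itshape
If $(N,\alpha)\ne(2,1)$, then \eqref{eq:main} has infinitely many classical $T$-periodic solutions for every admissible $W$ (Theorems \ref{thm:nonnewton} and \ref{thm:newton}). If $(N,\alpha)=(2,1)$, then in every dimension $d\ge2$ there are arbitrarily small admissible $W$ for which it has none (Theorem \ref{thm:counter}).
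\end{quote}
Thus, among the problems \eqref{eq:main}, the Kepler problem is the only one for which generalized solutions are needed.

The solutions are small clusters in which each body revolves around the centre of mass of the preceding ones. Nested motions of this kind go back to Hill and Moulton; see \cite{Meyer}. The idea of working close to the singularity, where every smooth perturbation is relatively small, is taken from \cite{Zhao}. By itself it does not prevent collisions, because the Kepler problem is degenerate: a weak force can drive the ellipses to degenerate segments. The new point is to balance the time scales. If the outermost body makes $k$ revolutions per period, we let the next one make about $k^2$, the next about $k^4$, and so on. The inner ellipses then precess through a bounded angle in one period, and this makes them nondegenerate. At the same time, their quadrupole moment acts on the outermost ellipse with the same order of magnitude as $W$. It produces a term $(1-e^2)^{-3/2}$, where $e$ is the eccentricity, which plays the part of the missing strong force.

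In Section \ref{sec:scaling} we rescale the problem. In Section \ref{sec:reduction} we reduce it to the search for critical points of a function on a compact manifold. The reduction follows the scheme of Weinstein \cite{Weinstein}, but it has to be redone, because the symplectic form degenerates in our limit. Sections \ref{sec:nonnewton} and \ref{sec:newton} treat the non-Newtonian and the Newtonian force. Section \ref{sec:appl} contains applications, including the $N$-body analogue of the forced equation of \cite{BOV} and perturbations that are not translation invariant. The counterexample is in Section \ref{sec:counter}.

\subsection*{Notation}
\begin{itemize}
\item $\T=\R/2\pi\Z$, and $\scalar{\cdot}{\cdot}$ is the Euclidean scalar product.
\item For $z=(x,y)$ and $z'=(x',y')$ in $\R^{2d}$, $\Omega(z,z')=\scalar{y}{x'}-\scalar{x}{y'}$. We write $Xg=(\partial_yg,-\partial_xg)$, so that $\Omega(Xg,\cdot)=-dg$.
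\item If $g$ depends on $z_1,\dots,z_n\in\R^{2d}$, then $X^{(j)}g$ is its Hamiltonian field with respect to $z_j$ alone, and $\{u,g\}_j=d_{z_j}u\,(X^{(j)}g)$.
\item Most objects depend on an integer $k\to+\infty$, which is usually omitted. A sequence of functions need only be defined on each compact set for $k$ large. It is \emph{bounded}, or \emph{convergent}, if this holds for every derivative, uniformly on compact sets. Weaker convergence is always specified.
\item $a\asymp b$ means $C^{-1}b\le a\le Cb$, with $C$ independent of $k$ and $t$.
\end{itemize}

\section{Derivation of a class of rescaled Hamiltonians}\label{sec:scaling}

Replacing $q(t)$ by $\beta^{-2/(\alpha+2)}q(\beta t)$, with $\beta=T/2\pi$, we may assume that $T=2\pi$. Put $M_j=m_0+\dots+m_j$, let $c_j$ be the centre of mass of $q_0,\dots,q_j$, and introduce the Jacobi vectors and the reduced masses
\[
r_j=q_j-c_{j-1},\qquad \mu_j=\frac{m_jM_{j-1}}{M_j},\qquad j=1,\dots,n.
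\]
Since $W$ is admissible, it is a function of $(t,r_1,\dots,r_n)$ and we can fix $c_n=0$. Then \eqref{eq:main} is the Euler--Lagrange system of $\sum_j\frac12\mu_j|\dot r_j|^2+U+W$, where
\[
U=\sum_{i<l}m_im_l\,\phi(q_l-q_i),\qquad \phi(x)=\frac1{\alpha|x|^\alpha}.
\]

We split $U$ and $W$ according to the innermost vector involved. For $1\le j<l\le n$ let
\[
U_{jl}=m_l\big[M_{j-1}\phi(q_l-c_{j-1})+m_j\phi(q_l-q_j)-M_j\phi(q_l-c_j)\big].
\]
The sum over $j$ telescopes, and we get
\[
U=\sum_j\mu_jM_j\phi(r_j)+\sum_{j<l}U_{jl}.
\]
We have $q_l-c_j=r_l+\sum_{j<i<l}(m_i/M_i)r_i$. The other two arguments of $\phi$ in $U_{jl}$ are obtained from this one by adding $(m_j/M_j)r_j$ and $-(M_{j-1}/M_j)r_j$. Hence $U_{jl}$ depends only on $r_j,\dots,r_l$, and its Taylor expansion in $r_j$ starts with
\begin{equation}\label{eq:taylor}
\tfrac12m_l\mu_j\,D^2\phi(q_l-c_j)[r_j,r_j].
\end{equation}
Similarly $W=W(t,0)+\sum_jW_j$, where
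\[
W_j=W(t,0,\dots,0,r_j,\dots,r_n)-W(t,0,\dots,0,r_{j+1},\dots,r_n).
\]
The term $W(t,0)$ does not affect the equations and is dropped.

Given positive integers $k_1,\dots,k_n$, we set
\[
a_j=\Big(\frac{M_j}{k_j^2}\Big)^{\frac1{\alpha+2}},\qquad r_j=a_jx_j,\qquad \dot r_j=a_jk_jy_j,\qquad
\sigma_j=\mu_ja_j^2k_j\asymp k_j^{-\frac{2-\alpha}{2+\alpha}} .
\]
In the variables $z_j=(x_j,y_j)$ the equations of motion become $\dot z_j=\sigma_j^{-1}X^{(j)}H$. They are Hamiltonian for the bracket $\{\cdot,\cdot\}=\sum_j\sigma_j^{-1}\{\cdot,\cdot\}_j$, with
\begin{equation}\label{eq:H}
H=H_0+F,\qquad H_0=\sum_j\sigma_jk_j\,h(z_j),\qquad F=-\sum_{j<l}U_{jl}-\sum_jW_j,
\end{equation}
where $h(x,y)=\frac12|y|^2-\phi(x)$. Suppose that $k_n\to\infty$ and $k_j/k_{j+1}\to\infty$. By \eqref{eq:taylor} and Taylor's formula with integral remainder,
\begin{equation}\label{eq:sizes}
\frac{U_{jl}}{\sigma_j}=\frac{m_l}{2M_l}\,\frac{k_l^2}{k_j}\Big(D^2\phi(x_l)[x_j,x_j]+o(1)\Big),
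\qquad
W_j=a_j\Big(\scalar{\nabla_{r_j}W(t,0)}{x_j}+o(1)\Big).
\end{equation}
Here $o(1)$ denotes a sequence converging to zero on the set where all $x_i\neq0$. Notice also that $a_j/\sigma_j\asymp k_j^{-\alpha/(\alpha+2)}\to0$.

We need the following description of the two-body Hamiltonian $h$. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:torus}
Let $s=1$ if $\alpha=1$, and $s=2$ otherwise. There are an open set $\Pcal\subset(\R^d\setminus\{0\})\times\R^d$, an open ball $B\subset\R^s$ centred at $0$, and a submersion $I\colon\Pcal\to B$ with the following properties.
\begin{enumerate}
\item The Hamiltonian fields $V=(V^1,\dots,V^s)$ of the components of $I$ generate a free action $\Theta$ of $\T^s$ on $\Pcal$.
\item $h=\hh(I)$, where $\hh$ is smooth and $D^2\hh(0)$ is invertible. The vector $\nu=\nabla\hh(0)$ is Diophantine: $|\nu\cdot b|\ge c|b|^{-2}$ for some $c>0$ and all $b\in\Z^s\setminus\{0\}$.
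\item With $\Sigma=I^{-1}(0)$, there is an equivariant diffeomorphism $\Gamma\colon B\times\Sigma\to\Pcal$ such that $I(\Gamma(b,\zeta))=b$ and $\Gamma(0,\zeta)=\zeta$.
\item If $\alpha\ne1$, then $\Sigma$ is compact. If $\alpha=1$, then $\Sigma=\{h=-\frac12,\ x\wedge y\ne0\}$, the action on $\Sigma$ is the Kepler flow, $\nu=1$ and $\hh''(0)=-3$.
\end{enumerate}
\end{lemma}

It follows that the $\Omega$-orthogonal complement of $T_\zeta\Sigma$ is the span of $V(\zeta)$. The torus $\T^{sn}$ acts on $\Pcal^n$ factor by factor. We call a function \emph{invariant} if it is invariant under this action, and we denote by $[g]$ the average of $g$ over it. We write $I_j=I(z_j)$.

We now choose the $k_j$ as functions of one large integer $k$.

\begin{case}[$\alpha\ne1$]
We take
\[
k\le k_n\le2k,\qquad k_{j+1}^3\le k_j\le2k_{j+1}^3,\qquad \dist(k_j\nu,\Z^2)\to0 .
\]
This is possible because the return times of a rotation of the torus to any neighbourhood of the origin have bounded gaps. We put $n_*=n$ and
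\[
f_j=-\sigma_j^{-1}\Big(W_j+\sum_{l>j}U_{jl}\Big).
\]
By \eqref{eq:sizes}, every $f_j$ converges to $f_j^\infty=0$.
\end{case}

\begin{case}[$\alpha=1$ and $n\ge2$]
Let $\gamma_j=2/3$ for $j\le n-2$, and let $\gamma_{n-1}=\gamma>0$ be a constant to be fixed in Section \ref{sec:newton}. We take
\[
k_n=k,\qquad k_j=\Big\lceil\frac{m_{j+1}}{M_{j+1}}\,\frac{k_{j+1}^2}{\gamma_j}\Big\rceil .
\]
With this choice $a_n$ and $\sigma_{n-1}$ have the same order:
\[
\frac{a_n}{\sigma_{n-1}}\to c_*\gamma^{-1/3},\qquad c_*=\frac{m_n^{1/3}}{\mu_{n-1}M_{n-1}^{2/3}} .
\]
We put $n_*=n-1$ and define $f_1,\dots,f_{n-1}$ as in Case 1, except that we add $-W_n/\sigma_{n-1}$ to $f_{n-1}$. By \eqref{eq:sizes}, $f_j$ converges to
\begin{equation}\label{eq:finf}
f_j^\infty=-\frac{\gamma_j}2\cdot\frac{3\scalar{x_{j+1}}{x_j}^2-|x_{j+1}|^2|x_j|^2}{|x_{j+1}|^5}
-\delta_{j,n-1}\,c_*\gamma^{-1/3}\scalar{\nabla_{r_n}W(t,0)}{x_n},
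\end{equation}
where $\delta_{j,n-1}$ is the Kronecker symbol.
\end{case}

In both cases
\[
F=\sum_{j\le n_*}\sigma_jf_j(t,z_j,\dots,z_n).
\]
Moreover, with $\eps=k^{-1/3}$, there is $K\in\N$ such that
\begin{equation}\label{eq:scales}
\frac1{k_n},\ \frac{k_{j+1}}{k_j}=O(\eps^3),\qquad k_1,\ \frac1{\sigma_1}=O(\eps^{-K}),\qquad
\sigma_n,\ \frac{\sigma_j}{\sigma_{j+1}},\ \dist(k_j\nu,\Z^s)\to0 .
\end{equation}

\section{Critical points of a reduced function and periodic solutions of (\ref{eq:main})}\label{sec:reduction}

This section treats the two cases together. Put $g_j=[f_j^\infty]$ for $j\le n_*$, and $g_n=0$ in Case 2. As we will see, the dynamics over one period is governed by the \emph{limit system} on $\R^{sn}\times\Sigma^n$,
\begin{equation}\label{eq:limit}
\dot\lambda_j=0,\qquad \dot\zeta_j=\big(D^2\hh(0)\lambda_j\big)\cdot V(\zeta_j)+X^{(j)}g_j(t,\zeta_j,\dots,\zeta_n).
\end{equation}
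The last field is tangent to $\Sigma$, because $g_j$ is invariant. We denote by $\Phi(\lambda,\zeta)\in\Sigma^n\subset\R^{2dn}$ the value at $t=2\pi$ of the second component of the solution starting at $(\lambda,\zeta)$.

\begin{proposition}\label{prop:red}
Let $\Mcal\subset\Sigma^n$ be a compact submanifold, possibly with boundary, and let $\lambda_*\colon\Mcal\to\R^{sn}$ be a smooth map with $\Phi(\lambda_*(\zeta),\zeta)=\zeta$. For each $j$, let $E_j(\zeta_j)\subset\R^{2d}$ be a linear subspace depending smoothly on $\zeta_j\in\Sigma$. Put $E(\zeta)=\prod_jE_j(\zeta_j)$, and let $P_\zeta$ be the orthogonal projection onto $E(\zeta)^\perp$. Assume that, for every $\zeta\in\Mcal$:
\begin{enumerate}
\item[(H1)] $\dim E(\zeta)=\dim\Mcal$, and the pairing $(\xi,v)\mapsto\sum_j\Omega(\xi_j,v_j)$ between $E(\zeta)$ and $T_\zeta\Mcal$ is nondegenerate;
\item[(H2)] the differential of $(\lambda,\zeta)\mapsto P_\zeta(\Phi(\lambda,\zeta)-\zeta)$ at $(\lambda_*(\zeta),\zeta)$ maps onto $E(\zeta)^\perp$.
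\end{enumerate}
Then for all large $k$ there is a smooth function $G_k$ on $\Mcal$ whose distinct critical points give distinct classical $2\pi$-periodic solutions of \eqref{eq:main}. These solutions satisfy $|q_i(t)-q_j(t)|\asymp a_j$ for $i<j$.
\end{proposition}

The proof rests on two lemmas.

\subsection{Removal of the fast oscillations}

For $\kappa\ge0$ let $\Ocal^j_\kappa$ be the class of finite sums of terms
\[
\eps^{a}\,I_j^{b_j}\cdots I_n^{b_n}\,u(t,z_j,\dots,z_n),\qquad a+|b_j|+\dots+|b_n|\ge\kappa .
\]
Here $a\ge0$ is an integer, the $b_i$ are multi-indices, and $u$ is a bounded sequence of functions, $2\pi$-periodic in $t$. We set
\[
\Fcal_\kappa=\sum_{j\le n_*}\sigma_j\Ocal^j_\kappa ,
\]
and we read $\kappa-1$ as $0$ when $\kappa=0$. Notice that $F\in\Fcal_0$. These classes have three elementary properties.
\begin{enumerate}
\item[(F1)] $\{\Fcal_0,\Fcal_\kappa\}\subset\Fcal_{\kappa-1}$. Indeed, a derivative lowers the order by at most one. Also, for $u\in\Ocal^i_0$, $v\in\Ocal^j_\kappa$ and $l_0=\max(i,j)$,
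\[
\{\sigma_iu,\sigma_jv\}=\sigma_{\min(i,j)}\sum_{l\ge l_0}\frac{\sigma_{l_0}}{\sigma_l}\{u,v\}_l ,
\]
and the ratios $\sigma_{l_0}/\sigma_l$ are bounded.
\item[(F2)] If $R\in\Fcal_\kappa$, the components $\sigma_l^{-1}X^{(l)}R$ of its Hamiltonian field belong to $\Ocal^1_{\kappa-1}$. This holds for the same reason.
\item[(F3)] If $u$ is any bounded sequence, then $\eps^{K+\kappa}u\in\sigma_1\Ocal_\kappa^1\subset\Fcal_\kappa$, by \eqref{eq:scales}.
\end{enumerate}

\begin{lemma}\label{lem:nf}
For every $\kappa\ge1$ there is a sequence of canonical changes of variables, $2\pi$-periodic in $t$ and converging to the identity, which transforms $H$ into
\begin{equation}\label{eq:nf}
\widetilde H=H_0+\sum_{j\le n_*}\sigma_j\bar f_j(t,z_j,\dots,z_n)+R .
\end{equation}
Here each $\bar f_j$ is invariant and converges to $g_j$, and $R\in\Fcal_\kappa$.
\end{lemma}

\begin{proof}
We describe one step, applied to a Hamiltonian $H=H_0+\bar F+R$ with $\bar F\in\Fcal_0$ invariant and $R\in\Fcal_\kappa$, $\kappa\ge0$.

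\textbf{Step 1.} Let $\Acal_i$ be the average over the torus acting on $z_i$, let $\partial_i$ be the vector of derivatives along that torus, and put $\Lcal_i=\nu\cdot\partial_i$. On functions with $\Acal_iu=0$ we invert $\Lcal_i$ by Fourier series along the orbits. Since $\nu$ is Diophantine, this loses only a fixed number of derivatives, so $\Lcal_i^{-1}$ preserves bounded sequences. The operators $\Acal_i$, $\partial_i$ and $\Lcal_i^{-1}$ commute with each other and with multiplication by functions of $I_1,\dots,I_n$. They create no dependence on new variables. Hence they preserve $\Fcal_\kappa$.

Define
\[
R_i=(1-\Acal_i)\Acal_{i-1}\cdots\Acal_1R,\qquad \chi=\sum_{i=1}^nk_i^{-1}\Lcal_i^{-1}R_i\in\eps^3\Fcal_\kappa .
\]
Then $\sum_iR_i=R-[R]$, and $\partial_lR_i=0$ for $l<i$. Since $\{\chi,H_0\}=\sum_lk_l\nabla\hh(I_l)\cdot\partial_l\chi$, we obtain
\[
\{\chi,H_0\}=R-[R]+Q,
\]
where
\[
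Q=\sum_i(\nabla\hh(I_i)-\nu)\cdot\partial_i\Lcal_i^{-1}R_i+\sum_{i<l}\frac{k_l}{k_i}\nabla\hh(I_l)\cdot\partial_l\Lcal_i^{-1}R_i .
\]
Only the terms of $R$ in $\sigma_j\Ocal^j_\kappa$ with $j\le i$ contribute to $R_i$. As $\nabla\hh-\nu$ vanishes at $0$ and $k_l/k_i=O(\eps^3)$, it follows that $Q\in\Fcal_{\kappa+1}$. Moreover $[Q]=0$.

\textbf{Step 2.} For fixed $t$, let $\Psi^\tau$ be the Hamiltonian flow of $\chi$. By (F2) its vector field is $\eps^3$ times a bounded sequence. So $\Psi^\tau$ is defined for $\tau\in[0,1]$ on each compact set when $k$ is large, and it converges to the identity. The change of variables $\Psi^1$ transforms $H$ into
\begin{equation}\label{eq:newH}
H\circ\Psi^1-\int_0^1(\partial_t\chi)\circ\Psi^\tau\,d\tau .
\end{equation}
Let $D=\{\cdot,\chi\}$, so that $\frac{d}{d\tau}(u\circ\Psi^\tau)=(Du)\circ\Psi^\tau$. We have
\[
DH_0=-R+[R]-Q\in\Fcal_\kappa,\qquad
D\Fcal_0\subset\eps^3\Fcal_{\kappa-1}\subset\eps\Fcal_{\kappa+1},\qquad
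\partial_t\chi\in\eps\Fcal_{\kappa+1},
\]
where the inclusion follows from (F1). Expand \eqref{eq:newH} by Taylor's formula in $\tau$. All the terms other than $H$ and $DH_0$ belong to $\eps\Fcal_{\kappa+1}$. Each further application of $D$ gains a factor $\eps^3$, so by (F3) the integral remainders also belong to this class when the order of the expansion is large enough. The new Hamiltonian is therefore
\[
H_0+(\bar F+[R])+R',\qquad R'\in-Q+\eps\Fcal_{\kappa+1}.
\]
In particular $R'\in\Fcal_{\kappa+1}$ and $[R']\in\eps\Fcal_0$.

\textbf{Step 3.} We start from $\bar F=0$, $R=F$ and iterate. The first step adds $[F]$ to the invariant part, and each later step adds an invariant element of $\eps\Fcal_0$. By averaging, each summand of such an element may be taken invariant. Hence $\bar f_j-[f_j]\in\eps\Ocal_0^j$, and the lemma follows.
\end{proof}

\subsection{The period map}

From now on we fix $\kappa=K+3$ and work with $\widetilde H$. We introduce variables $(\lambda,\zeta)\in\R^{sn}\times\Sigma^n$ by
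\begin{equation}\label{eq:rot}
z_j=\Gamma\big(\lambda_j/k_j,\ \Theta_{tk_j\nu}\,\zeta_j\big).
\end{equation}

\begin{lemma}\label{lem:conv}
In the variables \eqref{eq:rot}, the vector field of $\widetilde H$ converges to that of \eqref{eq:limit}. The convergence is $C^1$ in $(\lambda,\zeta)$ on compact sets, uniformly in $t$.

Consequently, wherever $\Phi$ is defined, the end points $z(0)$ and $z(2\pi)$ of a solution converge in $C^1_{\rm loc}$, as functions of the initial datum $(\lambda,\zeta)$, to $\zeta$ and $\Phi(\lambda,\zeta)$ respectively.
\end{lemma}

\begin{proof}
We consider the three parts of \eqref{eq:nf} in turn.

The term $H_0$, combined with the rotation in \eqref{eq:rot}, contributes $k_j(\nabla\hh(\lambda_j/k_j)-\nu)\cdot V$ to $\dot\zeta_j$. This converges to $(D^2\hh(0)\lambda_j)\cdot V$.

The invariant part does not change the $I_j$, and its field is unaffected by the rotation. The $j$-th component of this field is $\sum_{i\le j}(\sigma_i/\sigma_j)X^{(j)}\bar f_i$, with $i\le n_*$. It is evaluated where all $I_l=\lambda_l/k_l\to0$, so by \eqref{eq:scales} it converges to $X^{(j)}g_j$ on $\Sigma^n$.

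Finally, $I_l=O(\eps)$ when $\lambda$ is bounded. By (F2), the field of $R$ and its first derivatives are then $O(\eps^{\kappa-2})$. Passing to the variables \eqref{eq:rot} multiplies these bounds at most by $O(k_1)=O(\eps^{-K})$. So $R$ contributes $O(\eps)$.

The second statement follows from the dependence of solutions on the vector field, together with $2\pi k_j\nu\to0$ in $\T^s$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:red}]
For a solution of $\widetilde H$ on $[0,2\pi]$ put
\[
\Delta_j=z_j(2\pi)-z_j(0),\qquad \bar z_j=(\bar x_j,\bar y_j)=\tfrac12\big(z_j(2\pi)+z_j(0)\big).
\]
By Lemma \ref{lem:conv}, $P_\zeta\Delta$ converges in $C^1$ to $P_\zeta(\Phi-\zeta)$ near the graph of $\lambda_*$. The limit is a section of $E^\perp$ which vanishes on that graph. By (H1), the rank of $E^\perp$ equals the codimension of the graph in the $2dn$-dimensional manifold $\R^{sn}\times\Sigma^n$. By (H2), the differential of the section is then an isomorphism on the normal spaces. We apply the implicit function theorem in the fibres of the normal bundle. For large $k$ it gives smooth embeddings
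\[
\iota_k\colon\Mcal\to\R^{sn}\times\Sigma^n,\qquad \iota_k\to(\lambda_*,\mathrm{id})\quad\text{in }C^1,
\]
along which $\Delta_j\in E_j$ for every $j$.

For the solution starting at $\iota_k(\zeta)$ define
\[
G_k(\zeta)=\int_0^{2\pi}\Big(\sum_j\sigma_j\scalar{y_j}{\dot x_j}-\widetilde H\Big)dt-\sum_j\sigma_j\scalar{\bar y_j}{x_j(2\pi)-x_j(0)} .
\]
The differential of the integral is $\sum_j\sigma_j\scalar{y_j}{dx_j}\big|_0^{2\pi}$. Therefore
\begin{equation}\label{eq:dG}
dG_k=\sum_j\Omega(\sigma_j\Delta_j,\,d\bar z_j).
\end{equation}
Since $\bar z_j\to\zeta_j$ in $C^1(\Mcal)$, the pairing $(\xi,v)\mapsto\sum_j\Omega(\xi_j,d\bar z_j(v))$ converges uniformly to the one in (H1). It is thus nondegenerate for large $k$. Because $E$ is a product, the weighted vector $(\sigma_j\Delta_j)_j$ belongs to $E$, whatever the sizes of the weights. Hence $dG_k=0$ forces $\Delta=0$.

A critical point thus gives a $2\pi$-periodic solution of $\widetilde H$, and so of $H$. Different points give different initial data. These solutions stay in a compact subset of $\Pcal^n$ independent of $k$, so $|r_j|\asymp a_j$. For $i<j$, the difference $q_j-q_i-r_j$ is a fixed linear combination of $r_1,\dots,r_{j-1}$, and so it is $o(a_j)$. Hence $|q_j-q_i|\asymp a_j$, and the solutions are classical.
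\end{proof}

\section{Periodic classical solutions for non-Newtonian forces}\label{sec:nonnewton}

\begin{theorem}\label{thm:nonnewton}
Let $N\ge2$, $d\ge2$, $\alpha\in(0,2)\setminus\{1\}$, and let $W$ be admissible. For every large integer $k$, system \eqref{eq:main} has at least $N$ classical $T$-periodic solutions such that
\[
|q_i(t)-q_j(t)|\asymp k^{-2\cdot3^{n-j}/(\alpha+2)},\qquad 0\le i<j\le n .
\]
In particular, it has infinitely many classical $T$-periodic solutions.
\end{theorem}

\begin{proof}
We are in Case 1. All the $g_j$ vanish, so $\Phi_j(\lambda,\zeta)=\Theta_{2\pi D^2\hh(0)\lambda_j}\zeta_j$. Take $\Mcal=\Sigma^n$ and $\lambda_*=0$, and let $E_j(\zeta_j)$ be the Euclidean orthogonal complement of the span of $V(\zeta_j)$.

The space $E_j$ has dimension $2d-s=\dim\Sigma$, and it meets the $\Omega$-orthogonal complement of $T\Sigma$ only at zero. This is (H1). Since $D^2\hh(0)$ is invertible, the derivatives of $\Phi_j$ with respect to $\lambda_j$ span $E_j^\perp$. This is (H2).

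The manifold $\Mcal$ is a product of $n$ closed manifolds of positive dimension, so its cup-length with $\Z_2$ coefficients is at least $n$. By Lusternik--Schnirelmann theory $G_k$ has at least $n+1=N$ critical points, and Proposition \ref{prop:red} applies.
\end{proof}

\section{Periodic classical solutions for the Newtonian force}\label{sec:newton}

For $\alpha=1$ the manifold $\Sigma$ is not compact, since an ellipse can flatten to a collision orbit. The previous argument therefore fails, and we have to use the interaction between the bodies.

\begin{theorem}\label{thm:newton}
Let $N\ge3$, $d\ge2$, $\alpha=1$, and let $W$ be admissible. For every large integer $k$, system \eqref{eq:main} has at least $N$ classical $T$-periodic solutions such that
\[
|q_i(t)-q_j(t)|\asymp k^{-2^{n-j+1}/3},\qquad 0\le i<j\le n .
\]
In particular, it has infinitely many classical $T$-periodic solutions.
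\end{theorem}

We are now in Case 2. We first construct a manifold $\Mcal$ to which Proposition \ref{prop:red} applies. We then show that $G_k$ has interior critical points on it.

\subsection{The manifold $\Mcal$}

The quotient $\Qcal=\Sigma/\T$ is the space of oriented ellipses with a focus at the origin and semi-major axis $1$. The form $\Omega$ induces a symplectic form on it. For $\zeta_j\in\Sigma$ we denote by $\Pi_j$ the oriented plane of the ellipse, by $e_j$ its eccentricity, and by $A_j\in\Pi_j$ its eccentricity vector, which points to the pericentre and has length $e_j$. We use the same symbol for a subspace and for the orthogonal projection onto it.

The next formula is the classical averaged quadrupole interaction \cite{Harrington}, together with the contribution of $W$.

\begin{lemma}\label{lem:g}
Let $w(t)=\frac32c_*\nabla_{r_n}W(t,0)$, which does not depend on $\gamma$. On $\Sigma^n$, for $j\le n-1$,
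\[
g_j=-\frac{\gamma_j}{4(1-e_{j+1}^2)^{3/2}}\Big(1+\tfrac32e_j^2-3\big[|\Pi_{j+1}^\perp x_j|^2\big]\Big)+\delta_{j,n-1}\,\gamma^{-1/3}\scalar{w(t)}{A_n}.
\]
\end{lemma}

\begin{proof}
Consider one ellipse, with true anomaly $\vartheta$ and angular momentum $\ell=\sqrt{1-e^2}$. Along it $dt=|x|^2d\vartheta/\ell$ and $1/|x|=(1+e\cos\vartheta)/\ell^2$. Hence, for fixed $\xi\in\R^d$, the time average of $(3\scalar{x}{\xi}^2-|x|^2|\xi|^2)/|x|^5$ is
\[
\ell^{-3}\big(\tfrac32|\Pi\xi|^2-|\xi|^2\big)=\tfrac12\ell^{-3}\big(|\xi|^2-3|\Pi^\perp\xi|^2\big).
\]
In terms of the eccentric anomaly $u$ we have $dt=(1-e\cos u)\,du$ and $|x|=1-e\cos u$, and the coordinates of $x$ along the axes are $(\cos u-e,\ \ell\sin u)$. This gives $[|x|^2]=1+\frac32e^2$ and $[x]=-\frac32A$. The lemma follows from \eqref{eq:finf}.
\end{proof}

Let $\bar w$ be the mean value of $w$. We fix $\gamma>1$ so large that
\begin{equation}\label{eq:gamma}
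\tfrac34\gamma\in\N+\tfrac12,\qquad \tfrac34\gamma\big((1-\gamma^{-2})^{-3/2}-1\big)<\tfrac12,\qquad \gamma^{1/3}>\tfrac83|\bar w| .
\end{equation}
Let $\Mcal$ be the set of $\zeta\in\Sigma^n$ such that $e_n\le1/\gamma$ and, for every $j<n$, the ellipse of $\zeta_j$ is the positively oriented unit circle of $\Pi_n$. If $d=2$ we keep only one of the two orientations. Then $\Mcal$ is a compact connected manifold with boundary, of dimension $(n-1)+(2d-1)$.

A point of $\Mcal$ is determined by $\Pi_n$, the $n$ unit vectors $x_j/|x_j|\in\Pi_n$, and $A_n$. So $\Mcal$ is a disc bundle over
\[
\Mcal_0=\Mcal\cap\{e_n=0\}\cong\T^{n-1}\times S,
\]
where $S$ is a connected component of the manifold of orthonormal pairs in $\R^d$.

\begin{lemma}\label{lem:freq}
Let $\zeta\in\Mcal$ and $j\le n-1$. Regard $g_j$ as a function on $\Qcal$ of the $j$-th ellipse alone. Then the ellipse of $\zeta_j$ is a critical point of $g_j$. The linearized Hamiltonian field at this point has only the eigenvalues $\pm\mathrm{i}\omega_j$, where
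\[
\omega_j=\frac{3\gamma_j}{4(1-e_{j+1}^2)^{3/2}}\notin\Z .
\]
\end{lemma}

\begin{proof}
Let $b_1,b_2$ be a positive orthonormal basis of $\Pi=\Pi_{j+1}$. Near the unit circle of $\Pi$ we use coordinates $(\eta,u,v)\in\Pi\times\Pi^\perp\times\Pi^\perp$ on $\Qcal$. The plane of the ellipse is spanned by $b_1+u$ and $b_2+v$, and $\eta=\Pi A$. Up to terms of order at least three,
\[
e^2=|\eta|^2,\qquad \big[|\Pi^\perp x|^2\big]=\tfrac12(|u|^2+|v|^2).
\]
Let $L=\scalar{x\wedge y}{b_1\wedge b_2}$ be the component of the angular momentum in $\Pi$. To the same order,
\[
g_j=\text{const}-\tfrac12\omega_j|\eta|^2+\tfrac12\omega_j(|u|^2+|v|^2),\qquad
L=1-\tfrac12|\eta|^2-\tfrac12(|u|^2+|v|^2).
\]
In particular, the circle is a critical point of $g_j$.

The reflection across $\Pi$ acts symplectically on $\Qcal$. Its eigenspaces at the circle are $\{u=v=0\}$ and $\{\eta=0\}$, so these two subspaces are symplectically orthogonal. It follows that the linearized field of $g_j$ is $\omega_j$ times that of $L$ on the first subspace, and $-\omega_j$ times that of $L$ on the second. The flow of $L$ rotates the plane $\Pi$ with unit speed. It rotates the vector $\eta$, and the pair $(u,v)$, with unit speed as well. So the linearized field of $L$ has only the eigenvalues $\pm\mathrm{i}$.

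Finally, $\omega_j=1/2$ for $j\le n-2$, and $\omega_{n-1}\notin\Z$ by the first two conditions in \eqref{eq:gamma}.
\end{proof}

By Lemma \ref{lem:freq}, on $\Mcal$ we have $X^{(j)}g_j=\beta_jV(\zeta_j)$ for $j<n$, with smooth functions $\beta_j$. They do not depend on $t$, because the time-dependent term in \eqref{eq:finf} involves only $z_n$. We set
\[
\lambda_{*,j}=\beta_j/3\quad(j<n),\qquad \lambda_{*,n}=0.
\]
Since $\hh''(0)=-3$ and $g_n=0$, the points $(\lambda_*(\zeta),\zeta)$ are equilibria of \eqref{eq:limit}. We also set
\[
E_j=\R\,\nabla I(\zeta_j)\quad(j<n),\qquad E_n=V(\zeta_n)^\perp .
\]

\begin{lemma}\label{lem:H12}
With these choices, (H1) and (H2) hold.
\end{lemma}

\begin{proof}
We have $\dim E=(n-1)+(2d-1)=\dim\Mcal$. Suppose that $\xi\in E$ pairs to zero with $T\Mcal$. For $j<n$, the vector with $V(\zeta_j)$ in the $j$-th place and zero elsewhere is tangent to $\Mcal$. Pairing with it gives $dI(\xi_j)=0$, so $\xi_j=0$. The projection $T\Mcal\to T_{\zeta_n}\Sigma$ is onto, so $\xi_n\in\R V\cap E_n=\{0\}$. This proves (H1).

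The map $\Phi_j$ depends only on the variables with index at least $j$. The differential in (H2) is therefore block triangular, and it suffices to prove that each diagonal block is onto. We have $\partial_{\lambda_j}\Phi_j=-6\pi V(\zeta_j)$. This settles the block $j=n$, because $E_n^\perp=\R V$.

For $j<n$ the target is $E_j^\perp=T_{\zeta_j}\Sigma$, and we may work modulo $V$. The outer variables are at rest. So varying $\zeta_j$ gives the map $\exp(2\pi\Lambda_j)-\mathrm{Id}$ on $T\Qcal$, where $\Lambda_j$ is the linearized field of Lemma \ref{lem:freq}. This map is invertible because $\omega_j\notin\Z$.
\end{proof}

\subsection{The function $G_k$ on $\Mcal$}

By Lemma \ref{lem:g}, on $\Mcal$ we have
\[
\Gcal:=-\int_0^{2\pi}g_{n-1}\,dt=2\pi\Big(\frac{\gamma}{4(1-e_n^2)^{3/2}}-\gamma^{-1/3}\scalar{\bar w}{A_n}\Big).
\]

\begin{lemma}\label{lem:asym}
$\sigma_{n-1}^{-1}dG_k\to d\Gcal$ uniformly on $\Mcal$.
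\end{lemma}

\begin{proof}
Let $z(t)$ be the solution starting at $\iota_k(\zeta)$. All the estimates below are uniform in $\zeta\in\Mcal$. By Lemma \ref{lem:conv}, $\Delta_j\to0$ for every $j$, and for $t\in[0,2\pi]$ the point $z(t)$ stays at distance $o(1)$ from the $\T^n$-orbit of $\zeta$. In particular, the terms with $j\le n-1$ in \eqref{eq:dG} are $o(\sigma_{n-1})$.

To estimate the last term, put $\rho=\sigma_{n-1}/\sigma_n$. Let $\psi$ be a smooth invariant function of $z_n$. It commutes with $H_0$. Since $n_*=n-1$, equation \eqref{eq:nf} gives
\[
\frac{d}{dt}\psi(z_n)=\sum_{j\le n-1}\frac{\sigma_j}{\sigma_n}\{\psi,\bar f_j\}_n+\frac1{\sigma_n}\{\psi,R\}_n=\rho\big(\{\psi,g_{n-1}\}_n+o(1)\big).
\]
The function $\{\psi,g_{n-1}\}_n$ is invariant, so we may evaluate it at $\zeta$ with an error $o(1)$. Therefore
\[
\psi(z_n(2\pi))-\psi(z_n(0))=\rho\big(d\psi(Y)+o(1)\big),\qquad Y=\int_0^{2\pi}X^{(n)}g_{n-1}(t,\zeta)\,dt .
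\]
Apply this to $2d-1$ invariant functions forming local coordinates on $\Pcal/\T$. Their joint differential has kernel $\R V$, so it is injective on $E_n$. Since $\Delta_n\in E_n$ and $\Delta_n\to0$, we first get $\Delta_n=O(\rho)$. We then get that $\Delta_n/\rho$ converges to the vector of $E_n$ which is congruent to $Y$ modulo $V$.

As $\Omega(V,\cdot)$ vanishes on $T\Sigma$, equation \eqref{eq:dG} yields
\[
\sigma_{n-1}^{-1}dG_k\to\Omega(Y,d\zeta_n)=-\int_0^{2\pi}d_{\zeta_n}g_{n-1}\,dt .
\]
The function $g_{n-1}$ depends only on $t$, $\zeta_{n-1}$ and $\zeta_n$. By Lemma \ref{lem:freq}, its differential with respect to $\zeta_{n-1}\in\Sigma$ vanishes on $\Mcal$. So the limit is $d\Gcal$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:newton}]
Since $\Mcal$ is compact and connected, Lemma \ref{lem:asym} provides constants $C_k$ such that
\[
\widehat G_k:=\sigma_{n-1}^{-1}G_k-C_k\to\Gcal\qquad\text{uniformly on }\Mcal .
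\]
On $\Mcal_0$ we have $\Gcal=\pi\gamma/2$. On $\partial\Mcal$, where $e_n=1/\gamma$, the last condition in \eqref{eq:gamma} gives
\[
\Gcal\ge2\pi\Big(\frac\gamma4+\frac3{8\gamma}-\frac{|\bar w|}{\gamma^{4/3}}\Big)>\frac{\pi\gamma}2 .
\]
Hence, for large $k$, some compact sublevel set of $\widehat G_k$ contains $\Mcal_0$ and does not meet $\partial\Mcal$. In particular $G_k$ has an interior minimum.

Moreover, $\Mcal_0$ is a deformation retract of $\Mcal$ and a product of $n$ closed manifolds of positive dimension. Its category in $\Mcal$ is therefore at least $n+1$, and the sublevel set contains at least $n+1=N$ critical points. We conclude by Proposition \ref{prop:red} and Lemma \ref{lem:H12}, since $k_j\asymp k^{2^{n-j}}$.
\end{proof}

\section{Forcing terms and external fields}\label{sec:appl}

We first consider the $N$-body analogue of the equation studied in \cite{BOV}.

\begin{corollary}
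Let $N\ge3$, $d\ge2$, and let $p_0,\dots,p_n\colon\R\to\R^d$ be smooth and $T$-periodic. The system
\[
m_i\ddot q_i=-\sum_{j\ne i}m_im_j\frac{q_i-q_j}{|q_i-q_j|^3}+p_i(t),\qquad i=0,\dots,n,
\]
has a classical $T$-periodic solution if and only if $\sum_i\int_0^Tp_i\,dt=0$. In that case it has infinitely many.
\end{corollary}

\begin{proof}
Necessity follows by adding the equations and integrating. Conversely, if $P=\sum_ip_i$ has zero mean, then $M_n\ddot c=P$ has a $T$-periodic solution. The functions $q_i-c$ must solve \eqref{eq:main} with
\[
W=\sum_i\scalar{p_i-(m_i/M_n)P}{q_i}.
\]
This $W$ is admissible, and Theorem \ref{thm:newton} applies.
\end{proof}

\begin{remark}
In the Newtonian case there are also infinitely many classical subharmonics of every order $l\ge2$. Apply Theorem \ref{thm:newton} with period $lT$ and with $k>l$ prime. By \eqref{eq:rot} and Lemma \ref{lem:conv}, the projection of $r_n$ on the plane $\Pi_n$ has winding number $k$. So no smaller multiple of $T$ is a period.
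\end{remark}

\begin{remark}
Theorems \ref{thm:nonnewton} and \ref{thm:newton} remain true if the attraction is multiplied by a smooth, positive, $T$-periodic function $\mathsf{g}(t)$. Put $\varrho=\mathsf{g}^{-1/(2-\alpha)}$, $q=\varrho\,\tilde q$ and $d\tau=dt/\varrho^2$. For solutions with centre of mass at the origin, the equations take the form \eqref{eq:main} in the time $\tau$. The new perturbation is
\[
\varrho^2W(t,\varrho\tilde q)-\tfrac12\varrho^3\ddot\varrho\sum_im_i|\tilde q_i-\tilde c_n|^2,
\]
which is admissible for the period $\int_0^T\varrho^{-2}dt$.
\end{remark}

Translation invariance can be replaced by an assumption on the motion of the centre of mass.

\begin{theorem}
Let $(N,\alpha)\ne(2,1)$, and let $W$ be smooth and $T$-periodic in $t$. Assume that
\begin{equation}\label{eq:cm}
M_n\ddot c=\sum_i\nabla_{q_i}W(t,c,\dots,c)
\end{equation}
has a $T$-periodic solution $\hat c$ for which $1$ is not a Floquet multiplier. Then \eqref{eq:main} has a sequence of classical $T$-periodic solutions along which every $q_i$ converges uniformly to $\hat c$.
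\end{theorem}

\begin{proof}
We add the variable $z_{n+1}=(c_n,\dot c_n)\in\R^{2d}$, with weight $\sigma_{n+1}=M_n$ and with no torus acting on it. The functions $W_j$ and $w$ now depend on $c_n$. The Hamiltonian \eqref{eq:H} acquires the term
\[
H_c=\tfrac12M_n|\dot c_n|^2-W(t,c_n,\dots,c_n).
\]
We let the elements of $\Ocal^j_\kappa$ depend on $z_{n+1}$. Since $\sigma_n/\sigma_{n+1}\to0$, properties (F1)--(F3) still hold, and $\{H_c,\Fcal_\kappa\}\subset\Fcal_\kappa$. Thus $DH_c\in\eps\Fcal_{\kappa+1}$ in the proof of Lemma \ref{lem:nf}, and that lemma holds with $H_c$ added to \eqref{eq:nf}.

In Lemma \ref{lem:conv}, the limit system becomes the direct product of \eqref{eq:limit} and \eqref{eq:cm}. We replace $\Mcal$ by $\Mcal\times\{(\hat c(0),\dot{\hat c}(0))\}$ and take $E_{n+1}=\{0\}$. Condition (H1) is unchanged. The new diagonal block in (H2) is invertible by the assumption on $\hat c$. The proof of Proposition \ref{prop:red} then gives $\Delta_{n+1}=0$ along $\iota_k$, so \eqref{eq:dG} is unchanged.

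The proof of Theorem \ref{thm:nonnewton} now applies as written. So does that of Theorem \ref{thm:newton}, with $w$ evaluated along $\hat c(t)$.
\end{proof}

\section{The perturbed Kepler problem may have no classical periodic solution}\label{sec:counter}

It remains to treat $(N,\alpha)=(2,1)$. After passing to relative coordinates and rescaling, this is equation \eqref{eq:kepler} with $T=2\pi$. Weakly singular potentials without classical periodic solutions were considered in \cite{CST}. We need an example in which the singularity is exactly Keplerian, the perturbation is smooth, and the dimension is arbitrary.

\begin{theorem}\label{thm:counter}
For every $d\ge2$ there is $W\in C^\infty(\T\times\R^d)$, bounded together with all its derivatives, such that for all small $\delta>0$ the equation
\begin{equation}\label{eq:delta}
\ddot x=-\frac x{|x|^3}+\delta\nabla_xW(t,x)
\end{equation}
has no classical $2\pi$-periodic solution.
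\end{theorem}

\begin{proof}
Take $\beta\in C_c^\infty(-1,1)$ with $0\le\beta\le1$ and $\beta(0)=1$. For $r>0$ and $|t|\le\pi$ define
\[
\tau(r)=\frac1{10}\Big(\frac r{1+r}\Big)^{3/2},\qquad \psi(t,r)=e^{-r-1/r}\beta\Big(\frac t{\tau(r)}\Big),\qquad W(t,x)=\int_0^{|x|}\psi(t,r)\,dr,
\]
and extend $\psi$ and $W$ periodically in $t$. All the derivatives of $\psi$ vanish to infinite order at $r=0$ and decay exponentially at infinity. So $W$ is smooth and has the required bounds. Let $0<\delta\le1$ satisfy $\delta(\sup W+2\pi\sup|\partial_tW|)\le1$, and assume by contradiction that $x$ is a classical $2\pi$-periodic solution of \eqref{eq:delta}.

\textbf{Step 1.} The force is central, so $x\wedge\dot x$ is constant. If it vanishes, then $x$ moves on a ray and $r=|x|$ satisfies $\ddot r=-r^{-2}+\delta\psi<0$. This is impossible for a periodic function. Hence the motion is planar, and we can write $x=re^{\mathrm{i}\vartheta}$ with $r^2\dot\vartheta=\ell\ne0$. Then
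\[
\int_{-\pi}^{\pi}\frac{x}{|x|^3}\,dt=\frac1\ell\int_{-\pi}^{\pi}e^{\mathrm{i}\vartheta}\dot\vartheta\,dt=0 .
\]
Integrating \eqref{eq:delta} over a period, we obtain
\begin{equation}\label{eq:zero}
\int_{-\pi}^\pi\psi(t,|x|)\frac x{|x|}\,dt=0 .
\end{equation}

\textbf{Step 2.} The energy $\frac12|\dot x|^2-|x|^{-1}-\delta W$ has derivative $-\delta\,\partial_tW$. At a maximum point of $|x|$ we have $|\dot x|^2\le-\scalar{x}{\ddot x}\le|x|^{-1}$, so the energy is negative there. By the choice of $\delta$,
\begin{equation}\label{eq:speed}
|\dot x|^2\le2+\frac2{|x|}\qquad\text{at all times.}
\end{equation}

\textbf{Step 3.} Suppose that $|t|\le\pi$ and $\psi(t,r)>0$, where $r=|x(t)|$. Then $|t|<\tau(r)$. While the solution stays in the ball of radius $r/2$ centred at $x(t)$, inequality \eqref{eq:speed} bounds its speed by $2\sqrt{(1+r)/r}$. In a time $\tau(r)$ it therefore travels at most $r/5$. Hence $x(0)$ lies in that ball, and $\scalar{x(t)}{x(0)}>0$.

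So the scalar product of $x(0)$ with the integrand in \eqref{eq:zero} is non-negative. It is positive near $t=0$, which is a contradiction.
\end{proof}

\begin{remark}
By \cite{Zhao}, equation \eqref{eq:delta} has infinitely many generalized $2\pi$-periodic solutions. Theorem \ref{thm:counter} shows that all of them collide. Thus collisions cannot be removed from the theorems of \cite{BOZ,BDP,Zhao}. The example is not linear in $x$, and we make no claim about the two-body problem with $W=\scalar{p(t)}{x}$.
\end{remark}

\appendix
\section{Proof of Lemma \ref{lem:torus}}\label{app}

If $\alpha=1$, take
\[
I=(-2h)^{-1/2}-1,\qquad \Pcal=\{h<0,\ x\wedge y\ne0,\ |I|<\tfrac12\}.
\]
Then $\hh(I)=-\frac12(1+I)^{-2}$. By Kepler's third law, all the orbits of the flow of $I$ have minimal period $2\pi$. The map $\Gamma(b,(x,y))=((1+b)^2x,\ y/(1+b))$ has the required properties.

Let $\alpha\ne1$, and consider first the planar problem. The non-circular orbits with angular momentum $\ell>0$ and negative energy fill invariant tori. The action variables are $\ell$ and the radial action $J=J(h,\ell)$, and $h=\hh_0(J,\ell)$ on a connected cone. The scaling $(x,y)\mapsto(\varrho x,\varrho^{-\alpha/2}y)$ shows that $\hh_0$ is homogeneous of degree $\theta=-2\alpha/(2-\alpha)$.

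The ratio $\partial_\ell\hh_0/\partial_J\hh_0$ equals the angle from pericentre to apocentre divided by $\pi$. It tends to $(2-\alpha)^{-1/2}$ at the circular orbits, and to $(2-\alpha)^{-1}$ as $h\to0^-$ with $\ell$ fixed; see \cite[\S8]{Arnold}. Since $\alpha\ne1$, this ratio is not constant.

Euler's identity says that $D^2\hh_0$ maps the vector $(J,\ell)$ to $(\theta-1)\nabla\hh_0\ne0$. If $D^2\hh_0$ were singular everywhere, its range would be spanned by $\nabla\hh_0$, and the direction of $\nabla\hh_0$ would be constant. Hence $\nabla\hh_0$ is a diffeomorphism on some open set. (Nondegeneracy at every torus is proved in \cite{BDF}.) Almost every vector of $\R^2$ is Diophantine, so we can choose $(J_0,\ell_0)$ in this open set with $\nabla\hh_0(J_0,\ell_0)$ Diophantine.

In dimension $d$, define
\[
I=\big(J(h,|x\wedge y|)-J_0,\ |x\wedge y|-\ell_0\big),\qquad \Pcal=I^{-1}(B),
\]
where $B$ is a small ball. The components of $I$ are invariant under $O(d)$. Their flows therefore preserve $\Pi\times\Pi$ for every plane $\Pi$, because this set is fixed by the reflection across $\Pi$. On it they are the translations of the planar angle variables. So they define a free action of $\T^2$, and $I$ is a submersion. The map $I$ is also proper, since its fibres are the $O(d)$-orbits of the planar tori. Finally, choose a metric invariant under $\T^2$ and lift the radii of $B$ orthogonally to the fibres. This gives the equivariant trivialization $\Gamma$.\qed

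\end{document}
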